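\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\vol}{\mathrm{vol}}

\title{Asynchronous Leader Election, Coin Flipping and Byzantine Agreement\\ in Doubly Logarithmically Many Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kapron, Kempe, King, Saia and Sanwalani showed that $n$ asynchronous players can elect a leader and reach Byzantine agreement in polylogarithmic time, against a full-information adversary that schedules all messages and corrupts $(\frac13-\epsilon)n$ players in advance. We solve both problems, as well as collective coin flipping, in $O(\log\log n)$ rounds with the same resilience.

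For leader election and coin flipping this is optimal up to a triply logarithmic factor. We prove that $(1-o(1))\log\log n/\log\log\log n$ rounds are necessary against any linear number of corruptions, however long the messages are. With synchronous broadcast, $\log^\star n+O(1)$ rounds are known to suffice, so asynchrony has a provable cost.

The protocol selects committees using only evidence that the scheduler cannot create by delaying messages. The lower bound uses delays to reduce long messages to a few bits.
\end{abstract}

\section{Introduction}

How quickly can $n$ players elect an honest leader if an adversary controls some of them, sees every coin toss, and decides when each message arrives? The question belongs to the \emph{full-information model} of Ben-Or and Linial~\cite{BL}, in which there are no secrets and no computational assumptions. It is closely tied to collective coin flipping and to Byzantine agreement.

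In a synchronous network with broadcast, Russell and Zuckerman~\cite{RZ} and Feige~\cite{Feige} elect a leader in $\log^\star n+O(1)$ rounds against a constant fraction of corrupt players. For short messages, $\Omega(\log^\star n)$ rounds are necessary~\cite{RSZ,CGRS}. For arbitrarily long messages, it was shown only recently that one round is not enough~\cite{CG,Friedgut}. Without broadcast, the fastest synchronous Byzantine agreement protocols known to us take $O(\log n)$ rounds~\cite{BPV,GPV}. All of these results, and ours, concern corruptions chosen in advance. Adaptive corruptions force polynomially many rounds; see~\cite{Efron} and the references there.

In asynchronous networks the classical protocol of Bracha~\cite{Bracha} takes exponential time. Kapron, Kempe, King, Saia and Sanwalani~\cite{KKKSS} obtained polylogarithmic time against $(\frac13-\epsilon)n$ corruptions. Their protocols succeed with constant probability for leader election and with probability $1-o(1)$ for agreement. We know of no faster protocol in the literature, and of no super-constant lower bound at constant success probability for general protocols.

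In this paper we determine the number of rounds needed for asynchronous leader election and coin flipping, up to a factor of $O(\log\log\log n)$.

\paragraph{The model}
The adversary corrupts at most $t$ players before the execution. It is computationally unbounded, sees each coin when it is tossed, and schedules all deliveries. Players communicate by \emph{asynchronous broadcast}: a sender can broadcast at most one message under each tag, and a message that is sent by an honest player, or received by one, eventually reaches all honest players. For $t<n/3$, Bracha~\cite{Bracha} implements this over point-to-point channels. In his implementation ``eventually'' means within $O(1)$ time units, a unit being the longest delay between honest players.

In an \emph{$r$-round protocol} every message carries a round number in $[r]$. Whether, when and what a player sends in round $j$ depends only on its input, its coins, and the messages of earlier rounds that it has received so far. Players may wait for any condition, may use messages that arrive late, and toss finitely many coins. We do not restrict local computation.

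A \emph{leader election} protocol has success probability $p$ if, against every adversary, all honest players output the same honest player with probability at least $p$. A \emph{coin-flipping} protocol has success probability $p$ if, against every adversary and for each bit $b$, all honest players output $b$ with probability at least $p$. In \emph{Byzantine agreement} the players have input bits, and the honest players must output a common bit that is the input of one of them.

\begin{theorem}\label{thm:upper}
Let $\epsilon,\delta>0$ and $t\le(\frac13-\epsilon)n$. There are protocols for Byzantine agreement, coin flipping and leader election with $O_\epsilon(\log\log n)+O_{\epsilon,\delta}(1)$ rounds and messages of polynomial length, in which all honest players produce an output with probability at least $1-\delta$. The agreement protocol never produces a wrong output, and the other two have success probability $\Omega_{\epsilon,\delta}(1)$. Over point-to-point channels, the same bound holds for the running time.
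\end{theorem}

Letting $\delta$ tend to $0$ slowly gives asynchronous Byzantine agreement in time $O(\log\log n)$ with probability $1-o(1)$. Our second theorem shows that the bound is nearly optimal for the other two tasks.

\begin{theorem}\label{thm:lower}
Fix $\beta,p>0$. Every asynchronous coin-flipping or leader election protocol with success probability $p$ against $\beta n$ corruptions has at least
\[(1-o(1))\frac{\log\log n}{\log\log\log n}\]
rounds, regardless of the length of its messages.
\end{theorem}

The lower bound holds even if all players receive the same messages in the same order. It counts rounds, not time in units of the longest delay, and we do not prove it for Byzantine agreement.

\paragraph{Paper organization}
Section~\ref{sec:upper} proves Theorem~\ref{thm:upper}. Section~\ref{sec:cube} proves a statement about coalitions that reach rare subsets of the Boolean cube, and Section~\ref{sec:lower} deduces Theorem~\ref{thm:lower} from it. Section~\ref{sec:open} lists open problems. Logarithms are natural unless a base is shown.

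\section{The Protocols: Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

\paragraph{What fails without synchrony}
Feige's protocol lets each player join a random bin and keeps the lightest one. It therefore draws a conclusion from the absence of messages. A scheduler can delay the honest members of a bin, so that a bin of corrupt players looks lightest. It can also show different lightest bins to different players.

\paragraph{How we proceed}
Our players act only on \emph{certificates}, which are sets of received messages that remain convincing whatever arrives later. They never agree on a committee. Instead, we ensure that some committee is certified, that few are, and that all of them are good. One step makes the certified committees smaller, and another makes them fewer. Both steps use polls modelled on the random CNF formulas of Bourgain, Kahn and Kalai~\cite{BKK}. The use of committees and samplers follows~\cite{BrachaC,RZ,KKKSS}.

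Assume $\epsilon<1/3$. Put $\alpha=\frac13-\frac\epsilon4$ and $\theta_0=\frac{1+\alpha}{2(1-\alpha)}\in(\frac12,1)$, and fix $\theta\in(\theta_0,1)$. Since $\frac{\alpha}{1-\alpha}<\frac12$, there is $w_0$ such that for all $w\ge w_0$,
\begin{equation}\label{eq:w0}
84\Bigl(\frac{\alpha}{1-\alpha}\Bigr)^w\le2^{-w},\qquad 168\,w\,\theta_0^w\le\frac{\epsilon^2\theta^w}{2},\qquad \theta^w\le\frac12 .
\end{equation}

\subsection{Polls}

A \emph{committee} is a sequence of $k$ players, possibly with repetitions. Its positions are called \emph{seats}. For $w\ge w_0$ let
\[a=k2^{-w},\qquad b=84k\theta_0^w,\qquad M=\lceil20k(1-\alpha)^{-w}\rceil .\]
Note that $84a\le b\le k/2$. A \emph{jury} is a $w$-tuple of seats, and a \emph{panel} is a list of $M$ juries. Let $h(J)$ be the number of honest entries of the jury $J$.

\begin{lemma}\label{lem:panels}
There are $2k$ panels such that, for every set of at most $\alpha k$ corrupt seats:
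\begin{enumerate}
\item[(i)] every panel has at least $10k$ juries with $h(J)=w$;
\item[(ii)] some panel has at most $a$ juries with $h(J)=0$ and satisfies $\sum_J2^{-h(J)}\le b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose all entries uniformly and independently, and fix the corrupt seats. The count in (i) has mean at least $20k$, so a given panel violates (i) with probability at most $e^{-5k/2}$. The two quantities in (ii) have means at most $M\alpha^w\le a/4$ and $M(\frac{1+\alpha}2)^w\le b/4$. By Markov's inequality, each panel satisfies (ii) with probability at least $1/2$. A union bound over the corrupt sets gives total failure probability at most $2^k(2ke^{-5k/2}+4^{-k})<1$.
\end{proof}

Fix such panels. In a \emph{poll}, the holder of each entry of each jury broadcasts a fresh fair bit. A player considers a jury \emph{satisfied} once it has received a $1$ from one of its entries. A \emph{label} is a panel together with a set of at most $2b$ of its juries, called exceptions. The label is \emph{supported} once all other juries of that panel are satisfied. The poll is \emph{won} once some panel has at most $a$ unsatisfied juries.

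We say that such an event is \emph{sure} if it follows from the honest bits alone, and \emph{possible} if it follows when all corrupt bits are $1$. Both notions depend only on the honest bits. If the honest seats all take part, every honest player eventually observes a sure event. No honest player observes an event that is not possible.

\begin{lemma}\label{lem:poll}
Suppose that at most $\alpha k$ seats are corrupt.
\begin{enumerate}
\item[(a)] With probability at least $1-e^{-a}$, some label is surely supported.
\item[(b)] Each fixed label is possibly supported with probability at most $e^{-9a}$.
\item[(c)] The poll is surely won with probability at least $e^{-2b}$, and possibly won with probability at most $2ke^{-4a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Independently for each jury $J$, its honest bits are all $0$ with probability $2^{-h(J)}$. In the panel from Lemma~\ref{lem:panels}(ii), the number of such juries exceeds $2b$ with probability at most $e^{-b/3}$, which gives (a). In the same panel, all juries with $h(J)\ge1$ are surely satisfied with probability at least $\prod_J\exp(-2\cdot2^{-h(J)})\ge e^{-2b}$.

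A label has at least $9k$ entirely honest juries that are not exceptions. This gives (b), since $(1-2^{-w})^{9k}\le e^{-9a}$. Finally, among $10k$ entirely honest juries of a panel, the number that toss only zeros is binomial with mean $10a$. By Chernoff's bound it is at most $a$ with probability at most $e^{-4a}$. Sum over the panels.
\end{proof}

\subsection{Making the Committees Smaller}

A \emph{candidate of size $k$} consists of a committee with $k$ seats and a \emph{pool}, which is a sequence of $k^2$ players. It is \emph{$\sigma$-good} if at most a $\sigma$ fraction of the pool and at most an $\alpha$ fraction of the committee are corrupt. New committees will be drawn from the pool, so that their sampling errors do not accumulate.

The protocol proceeds in levels, each with its own rule for certifying candidates. Every rule asks only that certain messages have been received. Thus a candidate certified to one honest player is eventually certified to all of them.

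\begin{definition}
A level is an \emph{$(N,k,\sigma)$-level} in an execution if at least one and at most $N$ of its candidates are ever certified to honest players, and all of these are $\sigma$-good and have size $k$.
\end{definition}

Honest players toss coins for a candidate only after it has been certified to them. In the analysis we may therefore draw independent tables of coins in advance, and give the $i$-th table to the $i$-th candidate of the level to be certified. Each table is independent of the candidate that receives it, so Lemma~\ref{lem:poll} applies even though the adversary influences which candidates appear.

\begin{lemma}[Shrinking]\label{lem:shrink}
Let $w\ge w_0$, $a\ge\log k\ge1$, $k\theta^w\le k'\le k$ and $\sigma\le\alpha-\epsilon/2$. There is a two-round step such that, except with probability $2Ne^{-a}$, if the current level is an $(N,k,\sigma)$-level then the next is an $(Nk,k',\sigma+1/\sqrt{k'})$-level.
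\end{lemma}

\begin{proof}
Since $eM/(2b)\le2^w$, the number $\Lambda$ of labels is at most $2k(eM/2b)^{2b}\le2k\cdot2^{2bw}$. By~\eqref{eq:w0},
\[\log(8\Lambda)\le2bw\le\epsilon^2k'/2 .\]
Assign to each label two independent uniform sequences of positions in $[k^2]$, of lengths $k'^2$ and $k'$. Applied to a pool, they give a new pool and a new committee. Fix a set of at most $\sigma k^2$ corrupt positions. Call a label \emph{bad} if the resulting candidate is not $(\sigma+1/\sqrt{k'})$-good. By Hoeffding's inequality, the expected number of bad labels is at most $\Lambda(e^{-2k'}+e^{-\epsilon^2k'/2})\le1/4$. By independence, there are $k^2$ bad labels with probability at most $4^{-k^2}$. As there are at most $2^{k^2}$ corrupt sets, we can fix an assignment for which each of them has fewer than $k^2$ bad labels.

In the first round, the committee of each certified candidate runs a poll. In the second, each seat waits until it sees a supported label and broadcasts one. A new candidate is certified by a certified old candidate, the label broadcast by one of its seats, and the bits supporting that label. It is obtained by applying the label to the old pool.

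Each old candidate yields at most $k$ new ones. By Lemma~\ref{lem:poll}, a $\sigma$-good candidate has a surely supported label and no possibly supported bad label, except with probability $e^{-a}+k^2e^{-9a}\le2e^{-a}$. Take a union bound over the first $N$ candidates.
\end{proof}

\subsection{Making the Committees Fewer}

In a \emph{nomination round}, each of the $n$ players broadcasts the name of one candidate certified to it. A receiver regards a nomination as \emph{valid} once that candidate is certified to the receiver. Keeping only the validly nominated candidates leaves at most $n$ of them, and at least one if there was one before. We can do much better once the committees have logarithmic size. Put $\Gamma=3\cdot2^{w_0}$.

\begin{lemma}[Thinning]\label{lem:thin}
There is $\gamma=\gamma(\epsilon)\in(0,1/10)$ with the following property. For all large $N$ and $k=\lceil\Gamma\log N\rceil$, there is a two-round step such that, except with probability $3N^{-\gamma}$, if the current level is an $(N,k,\sigma)$-level then the next is an $(N^{1-2\gamma},k,\sigma)$-level.
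\end{lemma}

\begin{proof}
Fix a constant $w\ge w_0$ with $336\,\Gamma\theta_0^w\le1/2$, and put $\gamma=\Gamma2^{-w}/2$. For large $N$, Lemma~\ref{lem:poll}(c) shows that a poll of a good candidate is surely won with probability at least $N^{-1/2}$, and possibly won with probability at most $N^{-6\gamma}$.

The first round is a nomination round. In the second, the committee of each certified candidate runs independent polls numbered $1,\dots,\lfloor3N\rfloor$. A seat tosses its coins only after receiving $n-t$ valid nominations. A candidate is certified at the next level if, for some $j$, its $j$-th poll is won and it has at least $jn/(3N)$ valid nominations.

\emph{Some candidate survives.} Consider the first moment at which an honest player holds $n-t$ valid nominations. No honest coin of the second round has been tossed yet. If $n_C$ of these nominations name the candidate $C$, then a win in any of its first $\lfloor3Nn_C/n\rfloor$ polls certifies $C$. At most $N$ candidates are named, so the total number of such polls is at least $3N(n-t)/n-N\ge N$. One of them is surely won, except with probability $e^{-\sqrt N}$.

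\emph{Few candidates survive.} Let $u=N^{3\gamma}$. A candidate that survives through a poll $j>u$ has more than $un/(3N)$ nominations, so there are at most $3N^{1-3\gamma}$ of these. Among the first $N$ candidates, the expected number of good ones with a possibly won poll $j\le u$ is at most $Nu\cdot N^{-6\gamma}=N^{1-3\gamma}$. This number is at most $N^{1-2\gamma}/2$ except with probability $2N^{-\gamma}$. For large $N$ the lemma follows.
\end{proof}

\subsection{Reducing to Constant Size}

\begin{proposition}\label{prop:const}
There are a constant $N_*=N_*(\epsilon,\delta)$ and a protocol with $O_\epsilon(\log\log n)$ rounds such that the following holds with probability at least $1-\delta/2$. At its last level, at least one and at most $N_*$ candidates are certified. Their committees have a fixed size $k=O_{\epsilon,\delta}(1)$, and each has fewer than $k/3$ corrupt seats.
\end{proposition}

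\begin{proof}
Initially one candidate is certified. Its committee lists every player once and its pool lists every player $n$ times. This is a $(1,n,\frac13-\epsilon)$-level. If $n=O_{\epsilon,\delta}(1)$ we stop here, so assume that $n$ is large.

\emph{First phase.} Let $k_1=\lceil\Gamma\log n\rceil$. While $k>k_1$, apply Lemma~\ref{lem:shrink} with
\[w=\Bigl\lfloor\log_2\frac{k}{3\log n}\Bigr\rfloor\ge w_0,\qquad k'=\max\{k_1,\lceil k\theta^w\rceil\},\]
and follow it by a nomination round. Each application starts with at most $n$ candidates and has $a\ge3\log n$, so it fails with probability at most $2n^{-2}$. Write $x=k/(3\log n)$ and $c=\log_2(1/\theta)$. Then $\theta^w\le\min\{\frac12,2x^{-c}\}$. Hence $x$ becomes constant after $O(\log\log n)$ steps, and $k$ reaches $k_1$ after $O(1)$ more.

\emph{Second phase.} Start with $N=n$ and maintain $k=\lceil\Gamma\log N\rceil$. While $N>N_*$, apply Lemma~\ref{lem:thin}, and then Lemma~\ref{lem:shrink} with $w=w_0$ and $k'=\lceil\Gamma\log N^{1-\gamma}\rceil$. This is allowed because $a\ge3\log N$ and $k'\ge k/2$. At most $N^{1-2\gamma}k\le N^{1-\gamma}$ candidates remain, so we replace $N$ by $N^{1-\gamma}$. There are $O(\log\log n)$ iterations. Their failure probabilities sum to $\sum(3N^{-\gamma}+2N^{-2})$, which is below $\delta/4$ for large $N_*$.

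It remains to check the hypothesis on $\sigma$. The first phase increases $\sigma$ by $O(\log\log n/\sqrt{\log n})$. In the second phase the increments are bounded by a geometric series with sum $O(1/\sqrt{\log N_*})$. The total is below $\epsilon/4$, so $\sigma\le\alpha-\epsilon/2$ throughout.
\end{proof}

\subsection{Finishing the Proof}

From now on, ``committee'' means a certified committee of the last level. Proposition~\ref{prop:const} holds against every adversary. It therefore also holds conditioned on randomness drawn in advance for the later rounds, which we may regard as belonging to the adversary.

\paragraph{Coin flipping}
Every seat of every committee broadcasts a fair bit. A player outputs $v$ as soon as more than $k/3$ seats of one committee have sent it $v$. More than $2k/3$ seats are honest, so every honest player produces an output. For either $v$, with probability at least $2^{-N_*k}$ all honest bits of the first $N_*$ committees equal $v$, and then all outputs are $v$.

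\paragraph{Leader election}
We use a common-core argument, as in~\cite{CR}. After a nomination round, each player broadcasts a list of $n-t$ valid nominations. Each seat waits for $n-t$ such lists and for all their nominations to be valid. It then broadcasts the holder of a uniformly random seat of the committees named in those lists. A player waits for names from more than $2k/3$ seats of one committee, and outputs the most frequent name.

Consider the first honest player to hold $n-t$ such lists. Since $(n-t)^2/n>t$, some nomination occurs in more than $t$ of them. It therefore occurs in every collection of $n-t$ lists. Fix an honest member $z$ of the committee it names; this is done before any honest seat chooses a name. Each honest seat names $z$ with conditional probability at least $1/(N_*k)$. We may couple these choices with independent flags of that probability, drawn in advance, so that a set flag implies the choice $z$. All flags are set with probability at least $(N_*k)^{-N_*k}$, and then every honest player outputs $z$.

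\paragraph{Byzantine agreement}
We run Bracha's iteration~\cite{Bracha} with the coin above in place of local coins, following Rabin's paradigm~\cite{Rabin}. Each player holds a bit, initially its input.
\begin{enumerate}
\item Broadcast the bit.
\item After receiving $n-t$ bits, broadcast their majority, breaking ties to $0$.
\item After receiving $n-t$ valid messages of step 2, broadcast $v$ if more than $n/2$ of them equal $v$, and $\bot$ otherwise.
\item Receive $n-t$ valid messages of step 3, and only then toss any bits owed to this iteration's coin. If $2t+1$ of the messages equal a bit $v$, output $v$. If $t+1$ do, adopt $v$. Otherwise adopt the coin.
\end{enumerate}
A message in step 2 or 3 lists the messages from which it was computed. It is valid once these have been received, are valid, and yield it. Players keep participating after their output.

If all honest players hold $v$, then every valid message in steps 2 and 3 is $v$, so only $v$ is adopted or output. In any iteration at most one bit is valid in step 3. If someone outputs $v$, then everyone sees $t+1$ copies of $v$ and adopts it. Hence no wrong output is ever produced.

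Consider the first honest player to receive its $n-t$ messages in step 4. If one of them is a bit $v$, then everyone adopts $v$ or the coin. If all are $\bot$, then everyone adopts the coin, and we put $v=0$. In both cases $v$ is fixed before any honest bit of the coin is tossed. So with probability at least $2^{-N_*k}$ everyone adopts $v$, and outputs it in the next iteration. After $O_{\epsilon,\delta}(1)$ iterations the failure probability is at most $\delta/2$.

\medskip
In every step above, each wait is for a set of messages that honest players have already sent or received. With Bracha's broadcast these all arrive within $O(1)$ time, so each round takes $O(1)$ time. Messages have polynomial length because $2^w\le k\le n$ in every poll, for large $n$. This proves Theorem~\ref{thm:upper}.

\section{Reaching Rare Subsets of the Cube}\label{sec:cube}

Let $\mu$ be the uniform measure on $\{0,1\}^V$. For $A\subseteq\{0,1\}^V$ and $B\subseteq V$, let $A^B$ be the set of points that agree with some point of $A$ outside $B$. We say that $A^B$ is obtained by \emph{freeing} $B$. Write $V_\rho$ for a random subset containing each element independently with probability $\rho$.

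\begin{theorem}\label{thm:cube}
There is an absolute constant $C$ with the following property. Let $L\ge2$, $\beta,\xi\in(0,\frac12]$ and $\mu(A)\ge e^{-L}$. With probability at least $1/2$ over $R\sim V_\beta$, there is a set $J$ with $|J|\le(L/\beta\xi)^{C/\beta}$ and $\mu(A^{R\cup J})\ge1-\xi$.
\end{theorem}

The point is that $|J|$ is polynomial in $L$. Iterating the theorem of Kahn, Kalai and Linial~\cite{KKL} loses exponentially in $L$. Coalitions for rare sets were studied in~\cite{BKK}, but we need this stronger bound and prove it here.

We track the Dirichlet eigenvalue of $A$, a quantity studied by Friedman and Tillich~\cite{FT}. Let $u_i,v_i$ be the restrictions of a real function $f$ to $x_i=0$ and $x_i=1$, and put
\[D_if=\frac{v_i-u_i}2,\qquad \En(f)=\sum_i\Ex(D_if)^2=\sum_S|S|\hat f(S)^2,\qquad \tau(f)=\sum_i\Ex|v_i^2-u_i^2| .\]
Let $\lambda(A)$ be the minimum of $\En(f)$ over functions with $\Ex f^2=1$ that vanish outside $A$. It can only decrease when $A$ grows. Replacing $f$ by $|f|$ shows that there is a nonnegative minimizer; fix one for each $A$ and call it the \emph{ground state}. Since $(\Ex f)^2\le\mu(A)$ and $\mathrm{Var}f\le\En(f)$,
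\begin{equation}\label{eq:poincare}
1-\mu(A)\le\lambda(A).
\end{equation}
We also use Gross's logarithmic Sobolev inequality~\cite{Gross}: for every real $f$,
\[\Ent(f^2):=\Ex[f^2\log f^2]-\Ex f^2\log\Ex f^2\le2\En(f).\]

\subsection{Freeing One Coordinate}

\begin{lemma}\label{lem:one}
Let $f$ be the ground state of $A$. Then
\[\sum_i\log\frac{\mu(A^{\{i\}})}{\mu(A)}\ge\lambda(A)\qquad\text{and}\qquad\sum_i\bigl(\lambda(A)-\lambda(A^{\{i\}})\bigr)\ge\frac{\tau(f)}8 .\]
\end{lemma}

\begin{proof}
We have $\mu(A^{\{i\}})=\mu(A)+2\Ex(D_i1_A)^2\le2\mu(A)$. As $\log(1+y)\ge y/2$ on $[0,1]$, the first sum is at least $\En(1_A)/\mu(A)\ge\lambda(A)$.

For the second, write $\lambda=\lambda(A)$ and $Hf(x)=\frac12\sum_j(f(x)-f(x\oplus e_j))$. Minimality gives $Hf=\lambda f$ on $A$. Fix $i$, let $H'$ be $H$ without its $i$-th term, and put $g=\max(u_i,v_i)$. This function vanishes outside $A^{\{i\}}$. At a point where $g=v_i>0$,
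\[H'g\le H'v_i=\lambda v_i-\tfrac12(v_i-u_i),\]
and the case $g=u_i>0$ is symmetric. Multiplying by $g$ and averaging,
\[\En(g)\le\lambda\,\Ex g^2-\tfrac12\Ex\bigl[g\,|v_i-u_i|\bigr]\le\lambda\,\Ex g^2-\tfrac14\Ex|v_i^2-u_i^2| .\]
Since $\Ex g^2\le2$, we get $\lambda(A^{\{i\}})\le\lambda-\frac18\Ex|v_i^2-u_i^2|$.
\end{proof}

\subsection{Freeing a Random Set}

Lemma~\ref{lem:one} gives fast progress when $\tau(f)$ is much larger than $\lambda(A)$. In the opposite case we reveal a random part of the Fourier support of $f$ and use it to predict the rest. Conditioning on a random subset to gain predictability is familiar from~\cite{Montanari,RT}. Applying the logarithmic Sobolev inequality to orthogonal pieces of $f$ is in the spirit of~\cite{FS}.

\begin{lemma}[Key Lemma]\label{lem:key}
Let $f$ be the ground state of $A$, let $\lambda=\lambda(A)$, and suppose that $\tau(f)\le K\lambda$ with $K\ge1$. Let $T\sim V_\rho$. There is a random set $J$, jointly distributed with $T$, such that
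\[\Ex\,\lambda(A^{T\cup J})\le\tfrac34\lambda\qquad\text{and}\qquad\Ex|J|\le128K^2e^{1+16/\rho}\lambda .\]
\end{lemma}

\begin{proof}
Put $\kappa=1/(16K^2)$. For $i\in V$ and an assignment $z$ to $V\setminus(T\cup\{i\})$, let
\[d_i=\Ex[(D_if)^2\mid z],\qquad q_i=\frac{d_i}{\Ex[f^2\mid z]},\qquad c_i=\Ex_T\Ex_z\bigl[d_i1_{q_i>\kappa}\bigr],\]
where $0/0=0$ and $z$ is uniform in the last expression. The value of $c_i$ is unchanged if we condition on $i\in T$ or on $i\notin T$.

\smallskip\noindent\textbf{Case I: $\sum_ic_i\le\lambda/2$.}
Take $J=\emptyset$ and $g=(\Ex[f^2\mid x_{V\setminus T}])^{1/2}$. Then $\Ex g^2=1$ and $g$ vanishes outside $A^T$. Fix $i\notin T$ and $z$, and let $y_0,y_1$ be the two corresponding values of $g$. The triangle inequality gives $|y_1-y_0|\le2\sqrt{d_i}$, so $(D_ig)^2\le d_i$. Also $y_0+y_1\ge(2\Ex[f^2\mid z])^{1/2}$. Hence, when $q_i\le\kappa$,
\[(D_ig)^2\le\frac{\sqrt{2q_i}}4\,|y_1^2-y_0^2|\le\frac1{8K}\,\Ex\bigl[|v_i^2-u_i^2|\bigm|z\bigr].\]
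It follows that $\Ex_T\En(g)\le\sum_ic_i+\tau(f)/(8K)\le5\lambda/8$.

\smallskip\noindent\textbf{Case II: $\sum_ic_i>\lambda/2$.}
Let $\Sp$ be a random set, independent of $T$, with $\Pr[\Sp=S]=\hat f(S)^2$. Then $\Ex|\Sp|=\lambda$. Order $V$, and write $T_{<i}$ for the elements of $T$ before $i$. With $\Lambda=e^{1+16/\rho}$, define
\[P_i=\Pr[i\in\Sp\mid T_{<i},\ \Sp\cap T_{<i}],\qquad J=\{i\in V:P_i\ge\kappa/(8\Lambda)\}.\]
As $\sum_i\Ex P_i=\lambda$, the bound on $\Ex|J|$ holds.

For $S\subseteq W\subseteq V$, let $f_{W,S}(z)=\Ex_{x_W}[f(x_W,z)\chi_S(x_W)]$, where $\chi_S$ is the Fourier character. This function vanishes outside $A^W$, and its Fourier coefficients are $\hat f(S\cup S')$ for $S'\subseteq V\setminus W$. If it is nonzero, then
\[\lambda(A^W)\le\frac{\En(f_{W,S})}{\Ex f_{W,S}^2}=\Ex\bigl[|\Sp\setminus W|\bigm|\Sp\cap W=S\bigr].\]
The pair $(T,\Sp\cap T)$ determines $W=T\cup J$. Condition on this pair and average the last inequality over the values of $\Sp\cap W$. This gives
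\[\Ex\,\lambda(A^{T\cup J})\le\Ex|\Sp\setminus J|=\lambda-\sum_i\Pr[i\in\Sp\cap J].\]
The event $i\in\Sp\cap J$ is independent of the event $i\in T$. It remains to show that $\sum_i\Pr[i\in\Sp\cap J\mid i\in T]\ge\lambda/4$.

Introduce $Z\in\{0,1\}^{V\setminus T}$ with
\[\Pr[\Sp\cap T=S,\ Z=z\mid T]=2^{-|V\setminus T|}f_{T,S}(z)^2 .\]
This is consistent with the law of $\Sp\cap T$. For $i\in T$ put $Q_i=\Pr[i\in\Sp\mid T,Z,\Sp\cap T_{<i}]$. For fixed $T$, the chain rule for mutual information and the logarithmic Sobolev inequality give
\[\sum_{i\in T}\Ex\,\KL(Q_i\|P_i)=I(\Sp\cap T;Z)\le\sum_{S\subseteq T}\Ent(f_{T,S}^2)\le2\sum_{S\subseteq T}\En(f_{T,S})\le2\lambda .\]
Here $\KL$ is the divergence between Bernoulli distributions, and the first inequality replaces the marginal of $Z$ by the uniform distribution. Since $\KL(Q\|P)\ge Q(\log\frac QP-1)$, averaging over $T$ yields
\begin{equation}\label{eq:k1}
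\sum_i\Pr[i\in\Sp,\ Q_i>\Lambda P_i\mid i\in T]\le\frac{2\lambda}{\rho(\log\Lambda-1)}=\frac\lambda8 .
\end{equation}
By Parseval's identity in the variables of $T$, the variable $Z$ has density $\Ex[f^2\mid z]$, and for $i\in T$ the probability $\Pr[i\in\Sp\mid T,Z]$ is $q_i$ evaluated at $z=Z$. Therefore
\begin{align}
\sum_i\Pr[i\in\Sp,\ q_i>\kappa\mid i\in T]&=\sum_ic_i>\frac\lambda2,\label{eq:k2}\\
\sum_i\Pr[i\in\Sp,\ Q_i<q_i/8\mid i\in T]&\le\frac18\sum_i\Ex[q_i\mid i\in T]=\frac\lambda8 .\label{eq:k3}
\end{align}
If $q_i>\kappa$ and $q_i/8\le Q_i\le\Lambda P_i$, then $i\in J$. Subtracting \eqref{eq:k1} and \eqref{eq:k3} from \eqref{eq:k2} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cube}}

Give each coordinate an independent Poisson clock of rate $1$, and free the coordinate when its clock rings. The coordinates that ring by time $\beta$ can be coupled to lie inside $R\sim V_\beta$. We also free some additional coordinates, which form $J$. Let $\lambda_t$ be the eigenvalue of the current set at time $t$. It is non-increasing in $t$.

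Until time $\beta/2$ we only follow the clocks. The logarithm of the measure starts above $-L$, stays below $0$, and by Lemma~\ref{lem:one} has drift at least $\lambda_t$. Hence $\Ex\int_0^{\beta/2}\lambda_t\,dt\le L$, and so $\Ex\lambda_{\beta/2}\le2L/\beta$.

Split the remaining time into $m=\lceil5\log(16L/\beta\xi)\rceil$ phases of length $2s$, where $s=\beta/(4m)$. Put $K=32/s$. Consider a phase that starts with eigenvalue $\lambda$. Let $t_0$ be the first moment in its first half at which the ground state satisfies $\tau(f)\le K\lambda_{t_0}$, if there is one.

Before $t_0$, Lemma~\ref{lem:one} shows that $\lambda_t$ has drift at most $-K\lambda_t/8$. So the event that there is no $t_0$ contributes at most $e^{-Ks/8}\lambda=e^{-4}\lambda$ to the expected eigenvalue at the end of the phase. If $t_0$ exists, the coordinates that ring in $(t_0,t_0+s]$ form a fresh copy of $V_\rho$ with $\rho=1-e^{-s}\ge s/2$. Apply Lemma~\ref{lem:key} to the set at time $t_0$, and free the resulting additional coordinates at time $t_0+s$. This case contributes at most $3\lambda/4$.

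Thus each phase multiplies the expected eigenvalue by at most $4/5$. At the end,
\[\Ex\lambda_\beta\le\frac{2L}\beta\Bigl(\frac45\Bigr)^m\le\frac\xi8,\qquad \Ex|J|\le128K^2e^{1+32/s}\cdot\frac{10L}\beta\le\Bigl(\frac L{\beta\xi}\Bigr)^{O(1/\beta)} .\]
The theorem follows from Markov's inequality and~\eqref{eq:poincare}.\qed

\section{The Lower Bound: Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

We follow the backward induction of Russell, Saks and Zuckerman~\cite{RSZ}. If a random coalition wins the later rounds with small probability, then the first round must be steered into a rare event. With long messages, a small coalition cannot do this in general. For example, it cannot enforce the event that nobody sends a message of probability $1/n$. The scheduler removes this obstacle, since it can hide the few players who send that message.

\subsection{A Single Round}

Let $\nu$ be a product measure on a finite set $\Omega_1\times\dots\times\Omega_n$, where each $\Omega_i$ contains a symbol $*$, meaning ``hidden''. For a set $A$ and a coalition $B$, put
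\[A^{B,*}=\{x:\text{ some }y\in A\text{ has }y_i\in\{x_i,*\}\text{ for all }i\notin B\}.\]

\begin{lemma}\label{lem:round}
Let $\eta\in(0,\frac12]$, and suppose that each coordinate equals $*$ with probability at least $\eta$. If $L\ge1/\eta$ and $\nu(A)\ge e^{-L}$, then
\[\Pr_{B\sim[n]_\eta}\bigl[\nu(A^{B,*})\ge1-\eta\bigr]\ge\exp(-L^D),\qquad\text{where }D=O\Bigl(\frac{\log(1/\eta)}\eta\Bigr).\]
\end{lemma}

\begin{proof}
We use compression and binary encoding, as in~\cite{BKKKL}. Represent the symbols of each $\Omega_i$ by intervals partitioning $[0,1]$, with lengths equal to their probabilities and with $*$ first. The intervals are half-open, except for the last. Then $A^{\emptyset,*}$ becomes a finite union of boxes, and freeing $B$ in it gives $A^{B,*}$. For each $i$ it has the following property:
\begin{equation}\label{eq:P}
\text{if the set contains a point with }x_i<\eta,\text{ it contains the whole line through it in direction }i.
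\end{equation}

\emph{Compression.} To compress a set in direction $i$, replace its nonempty intersection with each line in that direction by the top interval of the same length. This preserves volume. It does not increase the volume obtained by freeing any $B$. Indeed, for $i\in B$ nothing changes, and for $i\notin B$ a union of top intervals is only as long as its longest member. Compression in direction $i$ preserves inclusions between slices in every other direction. It therefore preserves monotonicity and~\eqref{eq:P} in the other directions, and it clearly preserves~\eqref{eq:P} in direction $i$. After compressing once in each direction we obtain an increasing set $F$ satisfying~\eqref{eq:P}, with
\[\vol(F)\ge e^{-L}\qquad\text{and}\qquad\vol(F^B)\le\nu(A^{B,*})\quad\text{for all }B.\]

\emph{Rounding.} Let $\rho=\eta/3$, and choose $q=2^m\in[3/\eta^2,6/\eta^2)$. Put $G=\{a\in[q]^n:a/q\in F\}$. Since $F$ is increasing, the uniform measure $\mu$ on $[q]^n$ satisfies $\mu(G)\ge e^{-L}$. We claim that for every $B$,
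\begin{equation}\label{eq:round}
\mu(G^B)\le\Ex_{R\sim[n]_\rho}\vol(F^{B\cup R}).
\end{equation}
For uniform $a_i\in[q]$, let $\zeta_i=a_i/q$ if this is at least $\eta$, and let $\zeta_i=0$ otherwise. For uniform $x_i\in[0,1]$, let $\zeta_i'=1$ if $i\in R$, and let $\zeta_i'=x_i$ otherwise. Since $1/q\le\rho\eta$, for every $s\in[0,1)$ we have
\[\Pr[\zeta_i\le s]\ge\max(s,\eta)-1/q\ge(1-\rho)s=\Pr[\zeta_i'\le s].\]
So we can couple these variables, independently over $i$, with $\zeta_i\le\zeta_i'$. If $a\in G^B$, then $\zeta\in F^B$ by~\eqref{eq:P}. Hence $\zeta'\in F^B$ and $x\in F^{B\cup R}$, which proves~\eqref{eq:round}.

\emph{Applying Theorem~\ref{thm:cube}.} Regard $G$ as a subset of $\{0,1\}^{nm}$, and apply the theorem with density $\rho/m$ and error $\eta/2$. Give the coalition every player that owns a freed bit. Then, with probability at least $1/2$ over $R_1\sim[n]_\rho$, there is a set $J$ of at most $L^{O(m/\eta)}$ players with $\mu(G^{R_1\cup J})\ge1-\eta/2$.

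By~\eqref{eq:round} and Markov's inequality, an independent $R_2\sim[n]_\rho$ satisfies $\nu(A^{R_1\cup J\cup R_2,*})\ge1-\eta$ with probability at least $1/2$. A third independent set $R_3\sim[n]_\rho$ contains $J$ with probability $\rho^{|J|}$. Finally, $R_1\cup R_2\cup R_3$ can be coupled to lie inside $B\sim[n]_\eta$. The required probability is thus at least $\rho^{|J|}/4\ge\exp(-L^D)$.
\end{proof}

\subsection{Finishing the Proof: Many Rounds}

We may assume that $\beta\le1/3$ and that $n$ is large. Put $t=\lfloor\beta n\rfloor$, $\ell=\log\log n$ and $\eta=\beta p/(4\ell)$. Fix $\xi>0$, and suppose that an $r$-round protocol has success probability $p$, where
\[s:=r+1\le(1-\xi)\ell/\log\ell .\]

\paragraph{The reference execution}
Run the protocol in steps $j=1,\dots,s$. In step $j\le r$, each player $i$ is assigned a symbol $y^j_i$. This is either $*$ or the list of its round-$j$ messages, which may be empty. The listed messages are then delivered to everyone in a fixed order. In step $s$, the symbol is either $*$ or the player's output, with $\bot$ denoting no output. A player once marked $*$ remains marked, and its messages from that round on are not delivered.

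In the \emph{reference distribution}, each unmarked player is marked in each step independently with probability $\eta$, and the others follow the protocol. An unmarked player's next symbol is a function of its own coins and of the preceding transcript. Conditioning on a transcript prefix $h$ therefore leaves the players' coins independent. So the next vector of symbols has a product distribution $\nu_h$, in which every coordinate is $*$ with probability at least $\eta$.

With probability at least $1/2$, at most $t$ players are ever marked. Each such pattern of marks can be realized by an adversary that corrupts the marked players in advance and crashes them. By the success guarantee, there is a value $z$ for which the event
\[E=\{\text{at least }t+1\text{ symbols of step }s\text{ equal }z\}\]
has reference probability at least $p/(2n)$. For coin flipping we take $z=0$. For leader election $z$ is a suitable player.

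\paragraph{The attack}
An adversary with coalition $B$ can proceed as follows after a prefix $h$. It reads the next symbols of the unmarked honest players, adds random marks, and samples symbols for $B$. This produces $x\sim\nu_h$. It then realizes any $y$ in the support of $\nu_h$ with $y_i\in\{x_i,*\}$ for all $i\notin B$.

Marking an honest player costs no corruption. Its remaining messages are simply withheld until after step $s$, and then delivered. The adversary's choices depend on honest coins only through the symbols. Hence the coins of the unmarked honest players have the same conditional distribution as in the reference execution. Let $V_B(h)$ be the largest probability of reaching $E$ from $h$ in this way.

Call a prefix $h$ with $j$ steps remaining \emph{alive} if $\Pr[E\mid h]\ge\frac p{2n}2^{-(s-j)}$ under the reference distribution. The empty prefix is alive. Let $B_j$ be the union of $j$ independent copies of $[n]_\eta$. With $D$ as in Lemma~\ref{lem:round}, put $L_0=3\log n$ and $L_j=(2L_{j-1})^{D+1}$. We prove by induction on $j$ that every such alive prefix satisfies
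\begin{equation}\label{eq:ind}
\Pr\bigl[V_{B_j}(h)\ge1-j\eta\bigr]\ge e^{-L_j}.
\end{equation}

For $j=0$, an alive transcript belongs to $E$. For $j\ge1$, let $Y$ be the set of $y$ in the support of $\nu_h$ for which $(h,y)$ is alive. By averaging, $\nu_h(Y)\ge\frac p{2n}2^{-s}\ge n^{-2}$. Let
\[A=\{y\in Y:V_{B_{j-1}}(h,y)\ge1-(j-1)\eta\},\qquad L=2L_{j-1}.\]
The induction hypothesis gives $\Ex\,\nu_h(A)\ge n^{-2}e^{-L_{j-1}}\ge2e^{-L}$. So $\nu_h(A)\ge e^{-L}$ with probability at least $e^{-L}$ over $B_{j-1}$. In that case, by Lemma~\ref{lem:round}, with probability at least $\exp(-L^D)$ one more copy of $[n]_\eta$ lets the adversary reach $A$ with probability at least $1-\eta$. Since $L+L^D\le L_j$, this proves~\eqref{eq:ind}.

We have $2D+2=\ell^{1+o(1)}$, and therefore
\[\log L_s\le(2D+2)^s\log L_0\le(\log n)^{1-\xi+o(1)} .\]
In particular $L_s\le\sqrt n$. On the other hand, $\Ex|B_s|\le\beta n/4$, so Chernoff's bound gives $\Pr[|B_s|>\beta n/2]\le e^{-\beta n/12}<e^{-\sqrt n}$. By~\eqref{eq:ind}, some coalition $B$ of size at most $\beta n/2$ forces $E$ with probability at least $1-s\eta>1-p$. For leader election, add $z$ to this coalition.

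When $E$ occurs, some honest player has irrevocably output $z$. For leader election, that player has elected a corrupt leader. For coin flipping, the honest players have not all output $1$. Either way the success probability is below $p$, a contradiction. As $\xi>0$ was arbitrary, Theorem~\ref{thm:lower} follows.\qed

\section{Concluding Remarks and Open Problems}\label{sec:open}

\begin{itemize}
\item A factor of $\log\log\log n$ separates our two bounds. The attack uses a fresh coalition and fresh hidden players in every round, so each round receives only a $1/r$ share of the budget. We expect the answer to be $\Theta(\log\log n)$.

\item Does Theorem~\ref{thm:lower} extend to Byzantine agreement? Our attack forces any event of noticeable probability, but it must eventually release the hidden honest players. This cannot undo an output, although it may rescue an execution that was only stalled.

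\item The hidden messages remain delayed throughout the attack, so it gives no bound on time measured in units of the longest delay. Such a bound would apply to protocols that make optimistic use of synchrony, and seems to need a different argument.

\item The protocols are nonuniform, since the panels and the label assignments come from the probabilistic method. It would be good to have explicit constructions, and to reach the resilience $t<n/3$ with the same number of rounds.
\end{itemize}

\end{document}
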